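\documentclass[12pt]{amsart}
\usepackage{amsmath}
\usepackage{amssymb}
\usepackage{amsfonts}
\usepackage[T1]{fontenc}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{coro}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}

\newcommand{\C}{\mathbb{C}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\ee}{\mathbf{e}}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\Prob}{Prob}

\begin{document}

\title[Zero Lyapunov exponents on $J_\infty$]{Zero Lyapunov exponents on $J_\infty$ for infinitely renormalizable unicritical polynomials}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
Let $f(z)=z^d+c$, $d\ge 2$, be infinitely renormalizable, and let $J_\infty$ be the set of points that lie in the cycle of small Julia sets of every level. We prove that all invariant probability measures on $J_\infty$ have zero Lyapunov exponent. For $d=2$ this was conjectured by Levin and Przytycki. It follows that the Lyapunov exponent at $c$ exists and is zero. The main new estimate is the bound $|Df^p|\le \exp(C_d\sqrt p)$ on the small Julia sets of an arbitrary primitive renormalization of period $p$.
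\end{abstract}

\maketitle

\section{Introduction}
Let $f$ be a polynomial of degree at least $2$ with Julia set $J(f)$. The {\it Lyapunov exponent} of an $f$-invariant probability measure $\mu$ on $J(f)$ is
$$\chi(\mu)=\int\log|f'|\,d\mu .$$
It is never negative \cite{Pr1}. It is positive if $\mu$ is carried by a {\it hyperbolic set}, that is, by a compact invariant set on which $f$ is uniformly expanding. So the absence of measures with positive exponent on a compact invariant set is a strong form of the absence of hyperbolic subsets.

From now on $f(z)=z^d+c$, where $d\ge 2$ and the filled Julia set $K(f)$ is connected. A {\it renormalization} of period $p\ge 2$ is a restriction of $f^p$ to a neighborhood of $0$ which is polynomial-like of degree $d$ and has a connected filled Julia set $K$, see \cite{DH}, \cite{McM}. The sets $K_j=f^j(K)$, $j\in\Z/p\Z$, are its {\it small Julia sets}. The renormalization is {\it simple} if two of these sets can meet only at a point that separates neither. A simple renormalization is {\it primitive} if the $K_j$ are pairwise disjoint, and {\it satellite} otherwise. We call $f$ {\it infinitely renormalizable} if it has infinitely many simple renormalizations. In this case let $p_1<p_2<\dots$ be their periods, let $J_n\ni 0$ be the small Julia set of period $p_n$, and put
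$$J_\infty=\bigcap_{n\ge 1}\bigcup_{j=0}^{p_n-1}f^j(J_n).$$
This compact invariant set contains the critical orbit and contains no periodic points. It need not be totally disconnected.

For $d=2$, Levin and Przytycki \cite{LP1} proved that $J_\infty$ contains no hyperbolic sets, and conjectured that it carries no measure with positive exponent. In \cite{LP2} they proved the conjecture for quadratic polynomials with infinitely many satellite renormalizations. They also observed that it holds when $J(f)$ is locally connected, for example in the presence of complex bounds. This left open the maps whose renormalizations are eventually all primitive. For $d\ge 3$, the method of \cite{LP1} excludes only those minimal hyperbolic sets that are completely invariant in $J_\infty$.

We prove the conjecture in all degrees and for all combinatorics.

\begin{theorem}\label{thm:main}
Let $f(z)=z^d+c$, $d\ge 2$, be infinitely renormalizable. Then $\chi(\mu)=0$ for every $f$-invariant probability measure $\mu$ on $J_\infty$.
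\end{theorem}

\begin{coro}\label{coro}
For $f$ as in Theorem \ref{thm:main}:
\begin{enumerate}
\item[(i)] $\frac1n\log\max_{J_\infty}|Df^n|\to 0$ as $n\to\infty$; in particular, $J_\infty$ contains no hyperbolic sets;
\item[(ii)] $\frac1n\log|Df^n(c)|\to 0$ as $n\to\infty$;
\item[(iii)] every invariant probability measure on $J_\infty$ is supported on the omega-limit set $\omega(0)$.
\end{enumerate}
\end{coro}

Shen asked whether the upper Lyapunov exponent at a critical value of a polynomial can be positive if the polynomial is infinitely renormalizable around that value (see \cite{LP2}). By (ii), the answer is negative for unicritical polynomials. Parts (ii) and (iii) were obtained in \cite{LP2} for the class of maps considered there.

The primitive case of Theorem \ref{thm:main} follows from an estimate that involves one renormalization only and is uniform in the parameter.

\begin{theorem}\label{thm:prim}
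For every $d\ge 2$ there is a constant $C_d$ with the following property. If $f(z)=z^d+c$ has a primitive renormalization of period $p$, then
$$|Df^p(z)|\le\exp(C_d\sqrt p)\quad\mbox{ for all } z\in K_0\cup\dots\cup K_{p-1}.$$
In particular, $\chi(\mu)\le C_d/\sqrt p$ for every invariant probability measure $\mu$ on this union.
\end{theorem}

The trivial bound here is $\exp(C_dp)$. Complex bounds give much more, but they are known only under combinatorial restrictions; see \cite{KL}, \cite{KKL} for recent results in the primitive case.

Here is the idea of the proof. Puncture the plane at $O(p)$ points, among them the first $2p$ points of the critical orbit. The resulting surface has hyperbolic area $O(p)$. We surround the $p$ small Julia sets by curves made of external rays and equipotentials, which use essentially disjoint parts of the basin of infinity. By a length--area argument, one of these curves has hyperbolic length $O(\sqrt p)$, and Schottky's theorem converts this into the bound on the derivative. The difficulty is that a single ray may approach its landing point very slowly. In the primitive case we avoid this by choosing the rays at random from a Cantor set. In the satellite case there may be no such Cantor set, and we use the hypothetical positive exponent to trap the rays.

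The length--area estimate for random rays is modeled on Beurling's theorem on radial limits \cite{Be}. The finite hyperbolic area of a punctured sphere was recently used, in a different way, by Ye \cite{Ye} to exclude wandering domains. Petersen \cite{Pe} and Lim \cite{Lim} study the Lebesgue measure of $J_\infty$ and of its components. In the satellite case we take from \cite{LP2} the general plan: choose a typical point together with a controlled ray, and enclose its small Julia set in a domain that has a univalent pullback. The construction of the enclosing curve is different and works in any degree.

\section{Preliminaries}\label{prel}
This section fixes the notation and lists the known results that we use. The letter $C$ denotes positive constants that may change from line to line. They depend only on $d$, except in Lemma \ref{disks} and Section \ref{sec:main}, where they may also depend on $f$ and on the data fixed there. They never depend on the period.

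{\bf (A)}. Let $\sigma(\theta)=d\theta$ on $\R/\Z$. Denote by $\Psi(\theta,y)$, $y>0$, the point of the basin of infinity with B\"ottcher coordinate $e^{2\pi(y+i\theta)}$. We call $y$ the {\it height} of this point. The map $\Psi$ is univalent in $y+i\theta$ on the half-cylinder, and $f(\Psi(\theta,y))=\Psi(d\theta,dy)$. By Koebe's theorem,
\begin{equation}\label{koebe}
y|\Psi'|\le C\quad\mbox{ for } y\le 1.
\end{equation}
We parametrize the external ray $R_\theta$ by {\it depth}: $R_\theta(s)=\Psi(\theta,d^{-s})$. Thus $f(R_\theta(s))=R_{\sigma(\theta)}(s-1)$. The arc of the ray between the depths $s$ and $s'$ is denoted by $R_\theta[s,s']$.

Let $W=(\theta,\theta')$ be an arc of $\R/\Z$ such that $R_\theta$ and $R_{\theta'}$ land together. These rays bound the open {\it sector over} $W$. For $0<\eta\le1$, let $P(W,\eta)$ be the Jordan domain obtained by cutting this sector at height $\eta$. Its boundary consists of the landing point and of a path $\Gamma(W,\eta)$, which goes up $R_\theta$ to height $\eta$, follows the equipotential over $W$, and goes down $R_{\theta'}$.

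{\bf (B)}. Fix a simple renormalization of period $p$. For the facts in (B) and (C) see \cite{McM}, \cite{Mi} if $d=2$, and \cite{EMS}, \cite{Sch} in general.

There are two angles $t,\tilde t$ of exact period $p$ whose rays land at a periodic point $\beta\in K_1$, called the root. The sector $\Omega$ over the {\it characteristic arc} $I=(t,\tilde t)$ contains $c$, and $K_1\subset\Omega\cup\{\beta\}$. The sector $\Omega$ meets neither the other sets $K_j$ nor the forward orbit of $\partial\Omega$.

For $1\le N\le p$, the component of $f^{-N}(\Omega)$ whose closure contains $K_{1-N}$ covers $\Omega$ with degree $d$. The angles of the rays in this component form $d$ open arcs, the {\it windows} of $K_{1-N}$. Each of them is mapped by $\sigma^N$ affinely onto $I$. All $dp$ windows are pairwise disjoint, and the windows of $K_1$ lie in $I$. If a ray lands at a point of $K_j$ that is not an iterated preimage of $\beta$, then its angle lies in a window of $K_j$.

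{\bf (C)}. If the renormalization is primitive, then exactly two rays land at $\beta$. The parameter $c$ lies in a small copy of the Multibrot set. Let $f_0$ be the polynomial at the center of this copy; its critical point has period $p$. The maps $f$ and $f_0$ have the same characteristic arc and the same windows. Two rational rays that land together for $f_0$ also land together for $f$. A sector bounded by such rays meets $K_j$ if and only if the corresponding sector for $f_0$ meets the Fatou component of $f_0^j(0)$.

If the renormalization is satellite, then $\beta$ has period $p'=p/q$ with $q\ge2$, and $q$ rays land at $\beta$. They are permuted cyclically by $f^{p'}$. In particular, $t$ and $\tilde t$ belong to one cycle of $\sigma$. If $p'>1$, then $p'$ is the period of the preceding simple renormalization, and $\beta$ is the separating fixed point of $f^{p'}$ in the small Julia set $K_1'\supset K_1$ of that renormalization.

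If $f$ is infinitely renormalizable, then all its cycles are repelling and $c$ is not preperiodic. Every point of $J_\infty$ lies in exactly one small Julia set of each level.

{\bf (D)}. Let $W\supset I$ be an arc whose end rays land together at a point outside the critical orbit. Suppose that the sector over $W$ meets no $K_j$ other than $K_1$. Put $P_0=P(W,\eta)$, and let $P_{N+1}$ be the component of $f^{-1}(P_N)$ whose closure contains $K_{-N}$. We call the Jordan domains $P_N$ the {\it pullbacks of $P_0$ along the cycle}.

The domain $P_N$ meets no small Julia set other than $K_{1-N}$. Hence $f:P_{N+1}\to P_N$ has degree $d$ if $p$ divides $N$, and is conformal otherwise. For $1\le N\le p$, the curve $\partial P_N$ consists of $d$ lifts of $\Gamma(W,\eta)$ and of their end points. These lifts lie over the $d$ components of $\sigma^{-N}(W)$ that contain the windows of $K_{1-N}$.

{\bf (E)}. Let $\mu$ be an ergodic invariant probability measure on $J(f)$ with $\chi=\chi(\mu)>0$.

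(E1) \cite[Section 11.2]{PU}. For almost every full orbit $(x_i)_{i\in\Z}$, with respect to the natural extension of $\mu$, there are $r>0$ and $C_1>0$ as follows. For every $m\ge0$ there is a univalent branch $g$ of $f^{-m}$ on $B(x_0,r)$ with $g(x_0)=x_{-m}$ and $|g'|\le C_1e^{-\chi m/2}$.

(E2) \cite{Pr2}. Almost every point with respect to $\mu$ is the landing point of an external ray.

{\bf (F)}. Suppose that $f$ has no attracting or superattracting cycle in $\C$. The following estimates come from \cite{LPS}; they are stated in this form in \cite[Proposition 2.1]{JS}. For every $\lambda>1$ there is $\kappa_0\in(0,1)$ such that, for all $z$ and all $n\ge1$,
\begin{gather}
|Df^n(z)|\ge\kappa_0\lambda^{-n}\min_{0\le j<n}|f^j(z)|^{d-1},\label{lps1}\\
|Df^n(z)|\ge\kappa_0\lambda^{-n}\quad\mbox{ if } |f^n(z)|\le|f^j(z)| \mbox{ for } 0\le j<n.\label{lps2}
\end{gather}
Moreover, $\liminf\frac1n\log|Df^n(c)|\ge0$ by \cite[Theorem 1.1]{LPS}.

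\section{Length and area}\label{sec:area}
For a finite set $X\subset\C$ with $\#X\ge2$, we denote by $\ell_X$ the length in the hyperbolic metric of $\C\setminus X$. It can only increase if $X$ is enlarged. Given distinct points $a,b\in K(f)$, put
$$X_N=\{f^i(c),\ f^i(a),\ f^i(b):0\le i\le N\}.$$
For $m\le N$ the map $f^m:\C\setminus f^{-m}(X_N)\to\C\setminus X_N$ is a covering, hence a local isometry. Therefore every lift $\gamma'$ of a path $\gamma$ under $f^m$ satisfies
\begin{equation}\label{lift}
\ell_Y(\gamma')\le\ell_{X_N}(\gamma)\quad\mbox{ for } Y=X_{N-m}\ \mbox{ and for } Y=f^{-k}\{a,b\},\ 0\le k\le m.
\end{equation}

We divide the half-cylinder $0<y\le1$ into {\it boxes}. The boxes of level $k\ge0$ are
$$Q=[ld^{-k},(l+1)d^{-k})\times(d^{-k-1},d^{-k}],\qquad 0\le l<d^k.$$
The first factor is the {\it base} of $Q$. In this section a {\it path} is a union of at most three horizontal or vertical segments of the half-cylinder, and we identify it with its image under $\Psi$. The {\it energy} of a random path $\gamma$ is
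$$\mathcal E(\gamma)=\sum_Q\Prob(\gamma\cap Q\ne\emptyset)^2 .$$
For a non-random path this is the number of boxes that it meets.

\begin{lemma}\label{area}
Let $X\subset K(f)$ be finite, $\#X\ge2$. Let $\gamma_1,\dots,\gamma_n$ be random paths of energy at most $E$. Suppose that each box is met with positive probability by at most $M$ of them. Then
$$\frac1n\sum_{j=1}^n\mathbb E\,\ell_X(\gamma_j)\le C\sqrt{\frac{M\,E\,\#X}{n}}.$$
One can take $M=6d$ if there are open arcs $W_1,\dots,W_n$, covering no point more than twice, such that $\gamma_j\subset\overline{W_j}\times(0,|W_j|]$.
\end{lemma}

\begin{proof}
Let $\varrho$ be the hyperbolic density of $\C\setminus X$ and let $u=(\varrho\circ\Psi)|\Psi'|$. Since $\Psi$ is injective, the integral of $u^2$ over the half-cylinder is at most the hyperbolic area $2\pi(\#X-1)$.

For a box $Q$ of level $k$, put $A(Q)=d^{-k}\sup_Qu$. The function $\log u$ is subharmonic, and hence so is $u^2$. By the mean value inequality, $A(Q)^2\le C\int_{Q^*}u^2$, where $Q^*$ is the $d^{-k-1}/2$-neighborhood of $Q$. The sets $Q^*$ have bounded overlap, so
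$$\sum_QA(Q)^2\le C\,\#X .$$
The part of a path that lies in $Q$ has $\ell_X$-length at most $3A(Q)$. Put $w_j(Q)=\Prob(\gamma_j\cap Q\neq\emptyset)$. By the Cauchy--Schwarz inequality,
$$\sum_j\mathbb E\,\ell_X(\gamma_j)\le3\sum_{j,Q}A(Q)w_j(Q)\le3\Big(M\sum_QA(Q)^2\Big)^{1/2}(nE)^{1/2}.$$
This proves the inequality.

For the last claim, suppose that $\gamma_j$ meets a box $Q$ of level $k$. Then $|W_j|>d^{-k-1}$, and $\overline{W_j}$ meets the base of $Q$. So $W_j$ covers a length of at least $d^{-k-1}$ in the $d^{-k}$-neighborhood of the base. This can happen for at most $6d$ indices $j$.
\end{proof}

The next lemma shows that a large derivative forces long curves.

\begin{lemma}\label{schottky}
There is an absolute constant $C_0\ge 2e^2$ with the following property. Let $L$ be a continuum of diameter $\delta>0$, and let $F$ be a non-constant polynomial with $F(L)\subset L$. Let $a,b\in L$ satisfy $|a-b|=\delta$, let $Y=F^{-1}\{a,b\}$, and let $x\in L$. Call a radius $\rho$ admissible if
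$$C_0\delta/|F'(x)|\le\rho\le\delta/C_0 .$$
\begin{enumerate}
\item[(i)] If $\rho$ is admissible, then $Y$ meets $\{\rho/e<|z-x|<\rho\}$.
\item[(ii)] If $\rho_1<\rho_2$ are admissible and a curve $\gamma\subset\C\setminus Y$ joins the circles of radii $\rho_1$ and $\rho_2$ about $x$, then $\log(\rho_2/\rho_1)\le C_0\,\ell_Y(\gamma)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Conjugating by an affine map, we may assume that $a=0$ and $b=1$. Let $\rho\le1/2$, and suppose that $Y$ misses the annulus in (i). The circle $|z-x|=\rho/\sqrt e$ has bounded hyperbolic diameter in this annulus. It meets $L$, so it contains a point where $|F|\le1$. Since $F$ omits $0$ and $1$ in the annulus, Schottky's theorem bounds $|F|$ on the circle by an absolute constant. Cauchy's estimate gives $|F'(x)|<C_0/\rho$ if $C_0$ is large enough. This proves (i), in fact for all $\rho$ with $C_0/|F'(x)|\le\rho\le1/2$.

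Now let $\rho=|z-x|$ be admissible. Applying the above to $\rho$ and to $e^2\rho$, we find $y_1,y_2\in Y$ with $|z-y_1|\le2\rho$ and $\rho\le|y_1-y_2|\le9\rho$. The hyperbolic density of $\C\setminus\{0,1\}$ is bounded below on bounded sets. So the density of $\C\setminus\{y_1,y_2\}$ at $z$ is at least $1/(C_0\rho)$, if $C_0$ is large enough. The same then holds for $\C\setminus Y$, and (ii) follows by integration.
\end{proof}

The last lemma of this section is needed only in the satellite case.

\begin{lemma}\label{disks}
Suppose that $f$ has no attracting or superattracting cycle in $\C$, and let $\kappa>0$. The following holds for all large $p$. If $D$ is a disk of radius $e^{-\kappa p}$ centered at a point of $J(f)$ and $0\le n\le4p$, then every component of $f^{-n}(D)$ has diameter at most $e^{-\kappa p/(2d)}$.
\end{lemma}

\begin{proof}
We apply (F) with $\lambda^4=e^{\kappa/(4d)}$. Let $n\ge1$ and $Z=\{c,\dots,f^{n-1}(c)\}$. Suppose that $w=f^n(z)$ is at distance $r>0$ from $Z$. Let $\delta=|f^m(z)|$ be the smallest of the numbers $|f^j(z)|$, $0\le j<n$.

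The branch of $f^{-(n-m-1)}$ that sends $w$ to $f^{m+1}(z)$ is univalent on $B(w,r)$ and omits $c$. As $|f^{m+1}(z)-c|=\delta^d$, Koebe's theorem gives
$$|Df^{n-m-1}(f^{m+1}(z))|\ge r/(4\delta^d).$$
Applying (\ref{lps2}) to the first $m$ iterates, we get $|Df^n(z)|\ge\kappa_0\lambda^{-n}r/(2\delta)$. On the other hand, $|Df^n(z)|\ge\kappa_0\lambda^{-n}\delta^{d-1}$ by (\ref{lps1}). The geometric mean of these bounds with weights $1-1/d$ and $1/d$ is free of $\delta$:
$$|Df^n(z)|\ge\tfrac12\kappa_0\lambda^{-n}r^{1-1/d}.$$
Hence any lift under $f^n$, $n\le 4p$, of a radius of $D$ has length at most
$$\frac{2\lambda^n}{\kappa_0}\sum_{v\in Z}\int|w-v|^{1/d-1}|dw|\le Cp\,e^{-3\kappa p/(4d)}=:l .$$

We now argue by induction on $n$, the case $n=0$ being clear. Let $V$ be a component of $f^{-n}(D)$. By the induction hypothesis, the sets $f^i(V)$, $1\le i\le n$, have diameter at most $e^{-\kappa p/(2d)}$. If $f^i(V)$ and $f^{i+i'}(V)$ both contain $c$, where $i'>0$, then $|f^{i'}(c)-c|\le e^{-\kappa p/(2d)}$. Since $c$ is not periodic, $i'$ is bounded below by a quantity that tends to infinity with $p$. So only $o(p)$ of these sets contain $c$, and the degree of $f^n:V\to D$ is $e^{o(p)}$, uniformly in $D$, $n$ and $V$.

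Every point of $V$ is within distance $l$ of one of the $e^{o(p)}$ preimages of the center of $D$ that lie in $V$. As $V$ is connected, $\diam V\le2l\,e^{o(p)}\le e^{-\kappa p/(2d)}$ for large $p$.
\end{proof}

\section{Two combinatorial properties}\label{sec:comb}
We keep the notation of (B) and (C). The first property says that, in the primitive case, a large family of ray pairs separates $K_1$ from the other small Julia sets.

\begin{lemma}\label{cantor}
Suppose that the renormalization is primitive. Then there are an integer $m\le16p$, an open arc $I^*$ with $|I^*|\ge d^{-m}$, and a random arc $I_\omega$ with $\overline I\subset I_\omega\subset I^*$, such that the following hold.
\begin{enumerate}
\item[(i)] The end rays of $I_\omega$ land together at a point outside $\bigcup_jK_j$. The sector over $I_\omega$ contains $K_1$ and meets no other $K_j$.
\item[(ii)] For every $l\ge0$, each of the two end points of $I_\omega$ falls in a given arc of length $d^{-(l+1)m}$ with probability at most $3\cdot2^{-l}$.
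\item[(iii)] For $1\le N\le p$, call the components of $\sigma^{-N}(I^*)$ that contain the windows of $K_{1-N}$ the enlarged windows of $K_{1-N}$. No point lies in more than two of the $dp$ enlarged windows.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) The bounded Fatou components of $f_0$ have pairwise disjoint closures, because the renormalization is primitive. Collapse each of these closures to a point. This turns $K(f_0)$ into a dendrite $T$ with an induced map $\tau:T\to T$, and the landing of rays defines a semiconjugacy $\Pi:\R/\Z\to T$ from $\sigma$ to $\tau$.

Let $v_j\in T$ be the image of $f_0^j(0)$, and let $H\subset T$ be the tree spanned by the points $v_j$. We use the standard properties of Hubbard trees \cite{DH0}, \cite{Po}: the tree $H$ is invariant, $\tau$ is locally injective except at $v_0$, the point $v_1$ is an end point of $H$, and no non-degenerate arc of $H$ is mapped injectively by all iterates of $\tau$.

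Call the points $v_j$ and the branch points of $H$ {\it vertices}. Vertices are mapped to vertices. There are fewer than $2p$ edges, and each edge is mapped homeomorphically onto a union of edges. Let $\ee=[v_1,v]$ be the edge at $v_1$.

Some image of any edge contains $v_0$, so the next image covers $\ee$. Taking a shortest chain of coverings, we see that every edge contains an arc that is mapped homeomorphically onto $\ee$ in fewer than $2p$ steps. Furthermore, for some $i\le2p$ the map $\tau^i$ sends $\ee$ homeomorphically onto a union of at least two edges. Indeed, otherwise the images of $\ee$ would form an eventually periodic sequence of single edges, and all iterates would be injective on $\ee$. Consequently, there are arcs $\ee_0,\ee_1\subset\ee$ with disjoint interiors and integers $1\le m_0,m_1\le4p$ such that $\tau^{m_i}:\ee_i\to\ee$ is a homeomorphism for $i=0,1$.

(b) Let $S$ be the component of $T\setminus\{v\}$ that contains $v_1$, and put $I^*=\Pi^{-1}(S)$. This is an open arc containing $\overline I$. Its end rays are rational and land together for $f_0$, hence also for $f$. The only vertex in $S$ is $v_1$. By (C), the sector of $f$ over $I^*$ meets no $K_j$ other than $K_1$.

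Let $A$ and $A'$ be the two components of $I^*\setminus\overline I$. Let $V$ be the strip in the $f$-plane between the end rays of $I$ and those of $I^*$. It is simply connected and meets no $K_j$. The landing points on its two sides are different, since only two rays land at $\beta$.

The set $A\cup A'$ is the preimage under $\Pi$ of the component $Z$ of $T\setminus\partial\ee$ that contains the interior of $\ee$. Since $Z$ contains no vertices, $\tau^{m_i}$ maps the component of $T\setminus\partial\ee_i$ that contains the interior of $\ee_i$ homeomorphically onto $Z$. The angles of this component form one arc in $A$ and one arc in $A'$, and $\sigma^{m_i}$ maps these arcs affinely onto $A$ and $A'$ in some order. By (C), the four end rays of these arcs land in pairs for $f$ and bound a strip $V_i\subset V$. The strips $V_0$ and $V_1$ are disjoint, each separates the two sides of $V$, and $f^{m_i}:V_i\to V$ is conformal. Let $g_i:V\to V_i$ be the inverse maps.

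(c) The $16$ compositions of four maps $g_i$ send $V$ onto disjoint strips, which are linearly ordered between the two sides of $V$. Six of these compositions contain each of $g_0$ and $g_1$ twice. They are branches of $f^{-m}$, where $m=2m_0+2m_1\le16p$, and on the level of angles they map $A$ into $A$ and $A'$ into $A'$. Among these six choose two, $G_0$ and $G_1$, whose strips are neither the first nor the last in the order.

The closure of $G_i(V)$ is disjoint from $\partial V$. Indeed, another strip lies between $G_i(V)$ and each side of $V$, and the two sides of that strip have different landing points. So $G_0$ and $G_1$ map the part of $V$ below height $1$ into a compact subset of itself. By the Schwarz lemma, for every $\omega\in\{0,1\}^{\N}$ the images of this part under $G_{\omega_1}\circ\dots\circ G_{\omega_l}$ shrink to a point $z_\omega\in V$ as $l\to\infty$. The images of $A$ and $A'$ shrink to angles $\theta_\omega\in A$ and $\theta'_\omega\in A'$, whose rays land at $z_\omega$.

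Let $I_\omega\subset I^*$ be the arc between $\theta_\omega$ and $\theta_\omega'$, and choose $\omega$ according to the $(\frac12,\frac12)$-Bernoulli measure. Then (i) holds.

On $A$, the maps $G_0$ and $G_1$ act as different branches of $\sigma^{-m}$ with values in $A$. Hence $|A|\ge d^{-m}$, and in particular $|I^*|\ge d^{-m}$. The $2^l$ images of $A$ of generation $l$ are disjoint and have length at least $d^{-(l+1)m}$. Each of them contains $\theta_\omega$ with probability $2^{-l}$, and an arc of length $d^{-(l+1)m}$ meets at most three of them. The same applies to $A'$. This proves (ii).

(d) For $1\le N\le p$, let $S_N$ be the component of $\tau^{-N}(S)$ that contains $v_{1-N}$. Then $\Pi^{-1}(S_N)$ is the union of the enlarged windows of $K_{1-N}$. The only vertex in $S_N$ is $v_{1-N}$. This follows by induction, because $v_0$ is the only preimage of $v_1$, and $\tau:S_{N+1}\to S_N$ is a homeomorphism for $1\le N<p$.

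Suppose that $N<p$ and that $S_N$ meets $S$. Then $S\cup S_N$ contains the arc from $v_1$ to $v_{1-N}$, and this arc passes through $v\notin S$. Hence $v=v_{1-N}$, which can hold for at most one value of $N$. If $S_N$ meets $S_{N'}$, where $N<N'\le p$, then $S$ meets $S_{N'-N}$. So the difference $N'-N$ has only one possible value, and three of the sets $S_N$ cannot have a common point. This proves (iii).
\end{proof}

The second property says that, in the satellite case, rays landing on $K_1$ follow a ray of the root for at least half of the period. Compare the description of satellite sectors for $d=2$ in \cite[Section 2]{LP2}.

\begin{lemma}\label{shadow}
Suppose that the renormalization is satellite and $p'>1$. If $R_\theta$ lands at a point of $K_1$ that is not preperiodic, then the distance from $\theta$ to $\{t,\tilde t\}$ is at most $d^{-(p-p')}\le d^{-p/2}$.
\end{lemma}

\begin{proof}
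Let $\Theta$ be the Cantor set of angles whose $\sigma^{p'}$-orbits stay in the closed windows of $K_1'$. It contains $\theta$, $t$ and $\tilde t$, and $\theta\in I$. The set $\Theta$ splits into $d^{q-1}$ cylinders of generation $q-1$. Each of them spans an arc of length at most $d^{-(q-1)p'}=d^{-(p-p')}$.

The straightening of the renormalization of period $p'$ induces a monotone semiconjugacy $\Theta\to\R/\Z$ from $\sigma^{p'}$ to $\sigma$. It maps each of these cylinders onto an arc of length $d^{-(q-1)}$. It maps $\Theta\cap\overline I$ onto the closed characteristic arc of a fixed point with $q$ cyclically permuted rays. The $q$ arcs between these rays have lengths $l,dl,\dots,d^{q-1}l$, where $l$ is the length of the characteristic arc. So
$$l=\frac{d-1}{d^q-1}<d^{-(q-1)},$$
and no cylinder is contained in $\overline I$. Hence the arc spanned by the cylinder of $\theta$ contains $t$ or $\tilde t$.
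\end{proof}

\section{Proof of Theorem \ref{thm:prim}}\label{sec:prim}
1. Fix $i$ and a point $x\in K_i$. Put $\delta=\diam K_i$, choose $a,b\in K_i$ with $|a-b|=\delta$, and let $X=X_{2p}$. Then $\#X\le 6p+3$.

Take $m$, $I^*$ and $I_\omega$ from Lemma \ref{cantor}. Let $P_N$ be the pullbacks of the random domain $P(I_\omega,|I^*|)$ along the cycle. For $1\le N\le p$, the curve $\partial P_N$ consists of $d$ random paths $\gamma_W$ and of their end points. Here $W$ runs over the enlarged windows of $K_{1-N}$, and $\gamma_W\subset\overline W\times(0,|W|]$.

2. We claim that $\mathcal E(\gamma_W)\le Cp$. The path $\gamma_W$ meets at most four boxes of each level, and no boxes of level less than $N-1$. So the boxes of level $k$ contribute to the energy at most $4\max_Q\Prob(\gamma_W\cap Q\ne\emptyset)$, where the maximum is taken over this level.

Let $k\ge N+(l+1)m$ with $l\ge1$. Since $|W|\ge d^{-N-m}$, only the two vertical parts of $\gamma_W$ can meet a box of level $k$. The base of such a box is mapped by $\sigma^N$ onto an arc of length at most $d^{-(l+1)m}$. By Lemma \ref{cantor}(ii), the box is met with probability at most $6\cdot2^{-l}$. Therefore
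$$\mathcal E(\gamma_W)\le4\Big(2m+1+\sum_{l\ge1}6m2^{-l}\Big)\le Cp .$$

3. By Lemma \ref{cantor}(iii), we can apply Lemma \ref{area} to these $dp$ paths with $M=6d$. It gives
$$\frac1p\sum_{N=1}^p\mathbb E\,\ell_X(\partial P_N)\le C\sqrt p .$$
Fix $\omega$ and $N_0\in\{1,\dots,p\}$ such that $\ell_X(\partial P_{N_0})\le C\sqrt p$.

Choose $N\equiv1-i\pmod p$ with $p\le N-N_0<2p$. Then $K_i\subset P_N$, and $\partial P_N$ covers $\partial P_{N_0}$ with degree at most $d^2$. Put $F=f^p$ and $Y=F^{-1}\{a,b\}$. By (\ref{lift}),
\begin{equation}\label{short}
\ell_Y(\partial P_N)\le C\sqrt p .
\end{equation}
The map $F:P_N\to P_{N-p}$ has degree $d$, so $P_N$ contains at most $2d$ points of $Y$.

4. We apply Lemma \ref{schottky} with $L=K_i$. We may assume that $F'(x)\neq0$. Put
$$\rho_1=e^{2d}C_0\delta/|F'(x)|,\qquad \rho_2=\delta/C_0 .$$
If $\rho_1\ge\rho_2$, then $|F'(x)|\le e^{2d}C_0^2$ and we are done.

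Otherwise, by Lemma \ref{schottky}(i), the disk $B(x,\rho_1)$ contains at least $2d+1$ points of $Y$. So it is not contained in $P_N$, and $\partial P_N$ meets it. On the other hand, $\partial P_N$ surrounds $K_i$, so it has a point outside $B(x,\rho_2)$. By Lemma \ref{schottky}(ii) and (\ref{short}), $\log(\rho_2/\rho_1)\le C\sqrt p$. This means that $\log|F'(x)|\le C\sqrt p$.

The bound on the exponent follows, since $p\,\chi(\mu)=\int\log|Df^p|\,d\mu$. \qed

\section{Proof of Theorem \ref{thm:main}}\label{sec:main}
1. By \cite{Pr1} and the ergodic decomposition, it suffices to show that there is no ergodic measure $\mu$ on $J_\infty$ with $\chi=\chi(\mu)>0$. Suppose that $\mu$ is such a measure. By Theorem \ref{thm:prim}, all but finitely many renormalizations of $f$ are satellite.

By (E1) and (E2), there are constants $r,C_1,s_0>0$ and a set $\Lambda$ of measure greater than $0.99$ in the natural extension with the following properties. For every orbit $(x_i)\in\Lambda$, (E1) holds with these $r$ and $C_1$, and there is a ray $R_\theta$ landing at $x_0$ with
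\begin{equation}\label{tail}
R_\theta[s_0,\infty)\subset B(x_0,r/2).
\end{equation}
Throughout this section the sets $X_N$ are formed with two points $a,b\in J(f)$ such that $|a-b|=\diam J(f)$.

2. Let $n$ be large and $p=p_n$. We use the notation of (B) for the $n$-th renormalization, which is satellite. Put
$$m=\lfloor p/10\rfloor,\qquad s=\lceil p/5\rceil,\qquad \kappa=\chi/30,\qquad\kappa'=\kappa/(2d).$$

Each $K_i$ has measure $1/p$. So the union of the sets $K_k$ with $p/5\le k\le p/4$ has measure greater than $0.03$. Hence there are a full orbit $(x_i)$ in $J_\infty$, indexed so that $x_i\in K_i$, and a time $k\in[p/5,p/4]$, such that this orbit belongs to $\Lambda$ both at the time $k$ and at the time $j=k-m$. Note that $j\ge p/10$.

Put $B=B(x_j,r)$. For $i\le k$, let $g_i$ be the inverse branch on $B(x_k,r)$ with $g_i(x_k)=x_i$. For $i\le j$, let $h_i$ be the inverse branch on $B$ with $h_i(x_j)=x_i$.

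We have
\begin{equation}\label{big}
K_j\not\subset B .
\end{equation}
Indeed, otherwise $K_j$ would be a connected subset of $f^{-p}(B)$ containing $x_{j-p}$. It would then lie in $h_{j-p}(B)$, where $f^p$ is injective. But $f^p$ has degree $d$ on $K_j$. In the remaining steps we obtain a contradiction with (\ref{big}).

3. Let $R_{\theta_k}$ be the ray at $x_k$ given by (\ref{tail}). The branch $g_1$ maps its tail to the tail of a ray $R_{\theta_1}$ landing at $x_1\in K_1$. By Lemma \ref{shadow}, there is $u\in\{t,\tilde t\}$ within distance $d^{-p/2}$ of $\theta_1$. Let $R^i$ be the ray of angle $\sigma^{i-1}(u)$, where $i$ is taken modulo $p$. It lands at the point $\beta_i=f^{i-1}(\beta)\in K_i$.

Consider the short equipotential arc of depth $s+k-1$ from $R_{\theta_1}$ to $R^1$. Its image under $f^{k-1}$ is an equipotential arc of depth $s$ from $R_{\theta_k}$ to $R^k$, of angular length at most $d^{-p/4}$. By (\ref{koebe}), this image has Euclidean length at most $Cd^{s-p/4}$, which tends to $0$ as $n\to\infty$. So it lies in $B(x_k,r)$ by (\ref{tail}), and $g_1$ maps it back onto the first arc. Consequently,
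\begin{equation}\label{follow}
g_i(R^k(s))=R^i(s+k-i),\qquad 1\le i\le k .
\end{equation}

4. {\bf Claim 1}. {\it Given $\varepsilon>0$, we have $\ell_{X_m}(R^k[s,s+p])\le\varepsilon p$ for all large $n$.}

Consider the $m$ paths $\gamma_i=R^{k+i}[s-i,s-i+p]$, $0\le i<m$. Each of them meets at most $p+2$ boxes, all of level at least $p/10-1$.

Fix $\nu$. If $n$ is large, the base of such a box meets at most two windows of the $\nu$-th renormalization. By (B), the angle of $R^{k+i}$ lies in a window of $f^{k+i}(J_\nu)$. So a box is met by at most $2(m/p_\nu+1)\le3m/p_\nu$ of the paths. By Lemma \ref{area}, for some $i$,
$$\ell_{X_{2m}}(\gamma_i)\le Cp/\sqrt{p_\nu}.$$
The arc $R^k[s,s+p]$ is a lift of $\gamma_i$ under $f^i$. So the claim follows from (\ref{lift}) if $\nu$ is chosen large enough.

5. Put $Y=f^{-m}\{a,b\}$. In this step and in Step 8 we use Lemma \ref{schottky} with $L=J(f)$, $F=f^m$ and $x=x_j$. By (E1), $|Df^m(x_j)|\ge e^{\chi m/2}/C_1$. So all radii between $Ce^{-\chi p/20}$ and $1/C$ are admissible.

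By (\ref{follow}) and (E1), the point $R^j(s+m)$ is within distance $Ce^{-\chi p/20}$ of $x_j$. By Claim 1 and (\ref{lift}), the arc $R^j[s+m,s+m+p]$ has $\ell_Y$-length at most $\varepsilon p$. Take $\varepsilon=\chi/(100C_0)$. Then Lemma \ref{schottky}(ii) shows that, for large $n$,
\begin{equation}\label{caught}
R^j[s+m,s+m+p]\subset B(x_j,e^{-\kappa p}).
\end{equation}

6. Put $D=h_1(B)$. Since $j\ge p/10$, (E1) gives $D\subset B(x_1,e^{-\kappa p})$.

{\bf Claim 2}. {\it We have $|\beta_j-x_j|\le2e^{-\kappa'p}$. Each of the arcs $R_t[2p,\infty)$ and $R_{\tilde t}[2p,\infty)$ is mapped into $D$ by some $f^i$ with $0\le i<p$.}

The branch $g_j$ maps $B(x_k,r)$ into $B$, so $h_1\circ g_j=g_1$. By (\ref{follow}), $D$ contains the point $R^1(s+k-1)$.

Let $B'$ be the component of $f^{-p}(B)$ that contains $R^j(s+m+p)$. The map $f^{p-j+1}$ sends this point to $R^1(s+k-1)$. Hence $B'$ is a component of $f^{-(p-j+1)}(D)$, and $\diam B'\le e^{-\kappa'p}$ by Lemma \ref{disks}. Together with (\ref{caught}), this gives
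$$B'\subset B(x_j,2e^{-\kappa'p})\subset B .$$
If $R^j[s+m,s']\subset B$ for some $s'\ge s+m+p$, then $R^j[s+m+p,s'+p]\subset B'\subset B$. Starting from (\ref{caught}), we get by induction
$$R^j[s+m,\infty)\subset B,\qquad R^j[s+m+p,\infty)\subset B' .$$

The second inclusion gives the bound on $|\beta_j-x_j|$. Applying $h_1$ to the first one, we get $R^1[s+k-1,\infty)\subset D$, where $s+k-1\le p$. By (C), each of the rays $R_t$ and $R_{\tilde t}$ is of the form $R^{1-i}$ with $0\le i<p$. This proves the claim.

7. Let $P_N$ be the pullbacks of $P(I,|I|)$ along the cycle. Note that $|I|>d^{-p}$, since $t$ and $\tilde t$ have period $p$. Split $\Gamma(I,|I|)$ into the two {\it tails} $R_t[2p,\infty)$ and $R_{\tilde t}[2p,\infty)$ and the remaining {\it middle part}.

The curves $\partial P_N$, $1\le N\le p$, contain $dp$ lifts of the middle part, one in $\overline W\times(0,|W|]$ for each window $W$. Each lift meets at most $Cp$ boxes, and the windows are disjoint. By Lemma \ref{area}, there is $N_0\in\{1,\dots,p\}$ such that the $d$ lifts in $\partial P_{N_0}$ have total $\ell_{X_{2p}}$-length at most $C\sqrt p$.

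Choose $N\equiv1-j\pmod p$ with $m\le N-N_0<m+p$. Then $N\le3p$ and $K_j\subset\overline{P_N}$. Also $\beta_j\in\partial P_N$, because $f^N(\beta_j)=\beta$. The curve $\partial P_N$ covers $\partial P_0$ with degree at most $d^3$. So it is a union of at most $3d^3$ arcs of the following two kinds:
\begin{itemize}
\item lifts of the middle part, which have $\ell_Y$-length at most $C\sqrt p$ by (\ref{lift});
\item closures of lifts of the tails, which have diameter at most $e^{-\kappa'p}$ by Claim 2 and Lemma \ref{disks}.
\end{itemize}

8. Go around $\partial P_N$ starting from the point $\beta_j$, which is within distance $2e^{-\kappa'p}$ of $x_j$. Suppose that one of the arcs meets $\overline{B(x_j,\rho)}$, where
$$e^{-\kappa'p}\le\rho\le e^{-\kappa'p/2}.$$
If the arc is of the second kind, it lies in $\overline{B(x_j,2\rho)}$. If it is of the first kind, it lies in $B(x_j,e^{C\sqrt p}\rho)$ by Lemma \ref{schottky}(ii). As there are at most $3d^3$ arcs, for large $n$ we obtain
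$$\partial P_N\subset B(x_j,e^{-\kappa'p+C\sqrt p})\subset B .$$
Hence $K_j\subset\overline{P_N}\subset B$, which contradicts (\ref{big}). \qed

\begin{proof}[Proof of Corollary \ref{coro}]
(i) Suppose that $|Df^n(z_n)|\ge e^{\varepsilon n}$ for some $\varepsilon>0$, infinitely many $n$, and points $z_n\in J_\infty$. Let $\mu$ be a weak limit of the measures equidistributed on $z_n,\dots,f^{n-1}(z_n)$. It is an invariant measure on $J_\infty$. Since $\log|f'|$ is upper semicontinuous, $\chi(\mu)\ge\varepsilon$, contrary to Theorem \ref{thm:main}. In the other direction, $\max_{J_\infty}|Df^n|\ge1$, because $\int\log|Df^n|\,d\mu=0$ for every invariant measure $\mu$ on $J_\infty$.

(ii) Since $c\in J_\infty$, this follows from (i) and the last statement of (F).

(iii) The critical point is recurrent, so $\omega(0)$ is the closure of its orbit. We may assume that $\mu$ is ergodic. Suppose that its support has a point outside $\omega(0)$, and let $B$ be a small disk about this point. All branches of $f^{-n}$ are univalent on the concentric disk of twice the radius. As $B$ meets $J(f)$, their derivatives tend to $0$ uniformly on $B$ as $n\to\infty$. So there is $n_0$ such that $|Df^n(z)|\ge2$ whenever $n\ge n_0$ and $f^n(z)\in B$. A typical orbit visits $B$ with positive frequency. Cutting it at every $n_0$-th visit, we get $\chi(\mu)>0$, a contradiction.
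\end{proof}

\section{Final remarks}
1. For every $x\in J_\infty$ the set $\omega(x)$ carries an invariant measure. By Corollary \ref{coro}(iii), it therefore meets $\omega(0)$. For $d=2$ this was proved in \cite{LP1}.

2. We do not know whether $\sqrt p$ in Theorem \ref{thm:prim} can be replaced by a constant. Nor have we proved a bound that is uniform in $c$ for satellite renormalizations. The argument of Section \ref{sec:main} uses the measure $\mu$ to control the tails of the rays at the root, and the constants in (E) and (F) depend on $f$.

3. Lemmas \ref{area} and \ref{schottky} make no use of the fact that $f$ has only one critical point. This fact is used in Section \ref{sec:comb}, in the description of the windows, and through (F) in Lemma \ref{disks}. Shen's question for polynomials with several critical points is not settled here.

\begin{thebibliography}{McM}

\bibitem[Be]{Be} A. Beurling, {\it Ensembles exceptionnels}, Acta Math. 72 (1940), 1--13.

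\bibitem[DH1]{DH0} A. Douady, J. H. Hubbard, {\it \'Etude dynamique des polyn\^omes complexes}, Publ. Math. d'Orsay, 1984--1985.

\bibitem[DH2]{DH} A. Douady, J. H. Hubbard, {\it On the dynamics of polynomial-like mappings}, Ann. Sci. \'Ecole Norm. Sup. (4) 18 (1985), 287--343.

\bibitem[EMS]{EMS} D. Eberlein, S. Mukherjee, D. Schleicher, {\it Rational parameter rays of the Multibrot sets}, arXiv:1410.6729.

\bibitem[JS]{JS} Z. Ji, W. Shen, {\it The wandering domain problem for attracting polynomial skew products}, arXiv:2209.01715.

\bibitem[KKL]{KKL} J. Kahn, A. Kapiamba, M. Lyubich, {\it MLC for parabolically bounded primitive renormalization}, arXiv:2606.27272.

\bibitem[KL]{KL} J. Kahn, M. Lyubich, {\it A priori bounds for some infinitely renormalizable quadratic: IV. Elephant Eyes}, arXiv:2601.21905.

\bibitem[LP1]{LP1} G. Levin, F. Przytycki, {\it No hyperbolic sets in $J_\infty$ for infinitely renormalizable quadratic polynomials}, arXiv:2107.11962.

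\bibitem[LP2]{LP2} G. Levin, F. Przytycki, {\it On invariant measures of ``satellite'' infinitely renormalizable quadratic polynomials}, arXiv:2212.13070.

\bibitem[LPS]{LPS} G. Levin, F. Przytycki, W. Shen, {\it The Lyapunov exponent of holomorphic maps}, Invent. Math. 205 (2016), 363--382.

\bibitem[Li]{Lim} W. R. Lim, {\it Wandering continua, renormalization, and Lebesgue measure on Julia sets}, arXiv:2611.05949.

\bibitem[McM]{McM} C. McMullen, {\it Complex dynamics and renormalization}, Annals of Math. Studies 135, Princeton University Press, 1994.

\bibitem[Mi]{Mi} J. Milnor, {\it Periodic orbits, external rays and the Mandelbrot set: an expository account}, Ast\'erisque 261 (2000), 277--333.

\bibitem[Pe]{Pe} C. L. Petersen, {\it The intersection of nested filled-in little Julia sets have zero area}, arXiv:2610.33328.

\bibitem[Po]{Po} A. Poirier, {\it Hubbard trees}, Fund. Math. 208 (2010), 193--248.

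\bibitem[Pr1]{Pr1} F. Przytycki, {\it Lyapunov characteristic exponents are nonnegative}, Proc. Amer. Math. Soc. 119 (1993), 309--317.

\bibitem[Pr2]{Pr2} F. Przytycki, {\it Accessibility of typical points for invariant measures of positive Lyapunov exponents for iterations of holomorphic maps}, Fund. Math. 144 (1994), 259--278.

\bibitem[PU]{PU} F. Przytycki, M. Urba\'nski, {\it Conformal fractals: ergodic theory methods}, London Math. Soc. Lecture Note Series 371, Cambridge University Press, 2010.

\bibitem[Sch]{Sch} D. Schleicher, {\it On fibers and renormalization of Julia sets and Multibrot sets}, arXiv:math/9902156.

\bibitem[Ye]{Ye} Z. Ye, {\it Hyperbolic area of Fatou components and new proofs of no-wandering-domain theorems}, arXiv:2609.23834.

\end{thebibliography}

\end{document}
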